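# The shadowing lemma for lattices, and global rigidity on nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linear action of a higher-rank lattice has the shadowing property if and only if it is expansive. No element of the group needs to be hyperbolic. We deduce that every continuous action of such a lattice on a nilmanifold with expansive linear data is semiconjugate to an affine action, and that every smooth Anosov action on an infranilmanifold is smoothly conjugate to an affine action. This removes the lifting hypothesis from both global rigidity theorems of Brown, Rodriguez Hertz and Wang, and removes the need for a hyperbolic element from their topological theorem. For cocompact lattices in rank-one groups, we determine exactly which representations of the ambient group have shadowing.

## 1. Introduction

Let $\Gamma$ be a group with a finite symmetric generating set $S$, acting on a metric space. Following Osipov and Tikhomirov [OT], a *$\delta$-pseudo-orbit* is a family $(y_\gamma)_{\gamma\in\Gamma}$ with
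$$d(y_{s\gamma},sy_\gamma)\le\delta\qquad(s\in S,\ \gamma\in\Gamma).$$
The action has *shadowing* if for every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit stays within $\varepsilon$ of an orbit $(\gamma x)_{\gamma\in\Gamma}$. It has *Lipschitz shadowing* if one can take $\varepsilon=L\delta$ for all small $\delta$. It is *expansive* if there is $c>0$ with $\sup_\gamma d(\gamma x,\gamma x')>c$ whenever $x\ne x'$. An expansive action with shadowing is *topologically Anosov*.

All representations are finite-dimensional. For a representation, shadowing is automatically Lipschitz by scaling, and expansive means that no nonzero vector has a bounded orbit.

Throughout, $G$ is a connected noncompact semisimple Lie group with finite centre. A lattice in $G$ is *higher-rank* if every noncompact simple factor of $G$ has real rank at least 2.

Let $M=\Lambda\backslash N$ be a compact nilmanifold, and let $N=N_1\supset N_2\supset\cdots$ be the lower central series. An *affine map* of $M$ is one induced by $n\mapsto\theta(n)c$, where $c\in N$ and $\theta$ is an automorphism of $N$ with $\theta(\Lambda)=\Lambda$. An action by homeomorphisms of $M$ gives an outer action on $\Lambda$, hence representations on the vector spaces $V_i=N_i/N_{i+1}$. These are its *linear data*. For a torus this is the action on $H_1(M,\mathbb R)$.

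### Previous results

**Shadowing.** Osipov and Tikhomirov proved that an action of a virtually nilpotent group is topologically Anosov if one of its elements is. They showed that this fails for solvable groups and that no linear action of a nonabelian free group has shadowing. They asked which groups act on manifolds with shadowing.

Later positive results cover expansive principal algebraic actions (Meyerovitch [Me]), an action of a free group on the circle (Iglesias–Portela [IP]), and hyperbolic groups acting on their boundaries (Doucha [D]). Chung and Lee [CL] proved that topologically Anosov actions on compact spaces are topologically stable. To my knowledge, shadowing was not known even for $\mathrm{SL}_3(\mathbb Z)$ acting on $\mathbb R^3$ or $\mathbb T^3$.

**Global rigidity.** Margulis–Qian [MQ] and Fisher–Whyte [FW] constructed semiconjugacies to affine actions, assuming a lift of the action and an invariant measure of full support. The best general results without an invariant measure are due to Brown, Rodriguez Hertz and Wang.

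> **Theorem** ([BRW, Theorems 1.3 and 1.7]). Let a higher-rank lattice act by homeomorphisms on a compact nilmanifold, and suppose the action lifts to the universal cover.
>
> (i) If some element has hyperbolic linear data, the action of a finite-index subgroup is semiconjugate to an action by automorphisms, by a map homotopic to the identity.
>
> (ii) If the action is $C^\infty$ and some element is an Anosov diffeomorphism, this map can be taken to be a $C^\infty$ diffeomorphism.

They verify the lifting hypothesis under additional assumptions, such as an invariant measure or the vanishing of certain second cohomology groups. Lee [L] allows rank-one factors, assuming both a lift and an invariant measure. Lee and Maldonado [LM] recently classified *volume-preserving* Anosov actions of lattices in higher-rank simple groups on arbitrary closed manifolds. They ask whether an invariant volume always exists [LM, Question 1.2].

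### New results

**Theorem A (shadowing lemma for lattices).**

1. Let $\Gamma$ be any lattice in $G$, and let $\rho$ be an irreducible real representation of $G$ whose image has real rank at least 2. Then $\rho|_\Gamma$ has shadowing.
2. An arbitrary representation of a higher-rank lattice has shadowing if and only if it is expansive.

For example, the adjoint action of $\mathrm{SL}_3(\mathbb Z)$ has shadowing, although none of its elements does. So does $\mathrm{SL}_2(\mathbb Z)\times\mathrm{SL}_2(\mathbb Z)$ acting on $\mathbb R^2\otimes\mathbb R^2$.

**Theorem B.** Let a finitely generated group $\Gamma$ act by homeomorphisms $f_\gamma$ on a compact nilmanifold $M$. Suppose that each $V_i$ is topologically Anosov.

1. There are an affine action $(A_\gamma)$ and a continuous map $h:M\to M$, homotopic to the identity, with $h\circ f_\gamma=A_\gamma\circ h$ for all $\gamma\in\Gamma$. Such an $h$ is unique up to right translation by $N$.
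2. The action $(f_\gamma)$ of some finite-index subgroup lifts to the universal cover.
3. If $\Gamma$ is finitely presented, every affine action with these linear data is expansive and has Lipschitz shadowing.

**Theorem C (global rigidity).** Let $\Gamma$ be a higher-rank lattice.

1. Every action of $\Gamma$ by homeomorphisms of a compact nilmanifold with expansive linear data is semiconjugate to an affine action, by a map homotopic to the identity. Every affine action with expansive linear data has shadowing and is topologically stable.
2. Let $\Gamma$ act by homeomorphisms on a compact nilmanifold $M$. Suppose that one element is an Anosov diffeomorphism, or that $M$ is a torus and one element is topologically Anosov. Then the whole action is topologically Anosov and is topologically conjugate to an affine action.
3. Every $C^\infty$ action of $\Gamma$ on a compact infranilmanifold with an Anosov element is $C^\infty$ conjugate to an affine action.

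Part 2 is the analogue for lattices of the main theorem of [OT]. Part 3 answers the question of Lee and Maldonado on infranilmanifolds, for $G$ with finite centre. Its smoothness assertion comes from [BRW]. What is new is that the lifting hypothesis always holds on a finite-index subgroup.

In rank one there is a threshold. Let $G$ be simple of real rank one, and choose $H\in\mathfrak g$ such that $\operatorname{ad}H$ has eigenvalues $0,\pm1$ and possibly $\pm2$. Choose a Cartan subalgebra of $\mathfrak g_{\mathbb C}$ containing $H$, and positive roots that are nonnegative on $H$. Let $\mathcal B$ be the set of simple roots $\beta$ with $\beta(H)\neq0$; these satisfy $\beta(H)=1$. The set $\mathcal B$ has two elements for $\mathfrak{sl}_2(\mathbb C)$ and for $\mathfrak{su}(n,1)$ with $n\ge2$, and one element otherwise.

**Theorem D.** Let $\Gamma$ be a cocompact lattice in such a group $G$. Let $V$ be a nontrivial irreducible complex representation of $G$ with highest weight $\chi$. Put $\lambda=\chi(H)$ and $m_\beta=\langle\chi,\beta^\vee\rangle+1$.

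- If $\mathfrak g\ne\mathfrak{sl}_2(\mathbb C)$, the action of $\Gamma$ on $V$ has shadowing if and only if $\lambda>m_\beta$ for all $\beta\in\mathcal B$.
- If $\mathfrak g=\mathfrak{sl}_2(\mathbb C)$, it has shadowing if and only if $\lambda>m_\beta$ for some $\beta\in\mathcal B$.

For $\mathrm{SL}_2(\mathbb R)$ the condition never holds. For $\mathrm{Sp}(n,1)$ with $n\geq2$, it fails only for the first two fundamental representations. For $\mathrm{SL}_2(\mathbb C)$ and $V=\mathrm{Sym}^k\otimes\overline{\mathrm{Sym}^l}$, it says $|k-l|\ge3$. It follows that some closed hyperbolic 3-manifold groups have Anosov actions on tori that are globally topologically rigid (§5.3).

I do not treat nonuniform lattices in rank one, and the question of [OT] remains open for general groups.

### Method

The classical shadowing series recovers the most expanded coordinate of the unknown orbit. Doing this in every direction gives a section of a vector bundle over the flag manifold. Higher rank forces the section to be polynomial along each simple root subgroup, and we show that such a section comes from a single vector. Only the highest weight is used, so zero weights cause no trouble. To avoid lifting, we apply shadowing to pairs of points, for which the ambiguity in the lifts cancels.

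The use of this series to build semiconjugacies goes back to Franks [F]. Applying it to diagonal flows on $G/\Gamma$, including singular ones, is an idea of [BRW]. The gluing step is in the spirit of Mostow's use of the Tits building and of Ronan–Smith [RS]. The operators in §5 are the first Bernstein–Gelfand–Gelfand operators.

## 2. Preliminaries

**Lemma 1.** Let $V$ be a representation of a finitely generated group $\Gamma$.

(a) If $\Gamma$ is infinite and $V$ has shadowing, then $V$ is expansive.

(b) Shadowing and expansivity are each unchanged by passing to a finite-index subgroup, by dividing by a finite normal subgroup that acts trivially, or by multiplying the representation by a commuting representation $\kappa$ with bounded image. A direct sum has shadowing if and only if its summands do.

*Proof.* (a) Choose the norm so that $\Gamma$ acts isometrically on the subspace $V_0$ of vectors with bounded orbit. If $v\in V_0$ is a unit vector, then $y_\gamma=\min(|\gamma|_S,R)\,\gamma v$ is a bounded 1-pseudo-orbit, where $|\gamma|_S$ is word length. A vector $w$ that $L$-shadows it lies in $V_0$ and satisfies $R-L\le|w|\le L$. This is impossible for $R>2L$.

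(b) For each fixed $\eta$, a $\delta$-pseudo-orbit satisfies $|y_{\eta\gamma}-\eta y_\gamma|\le C_\eta\delta$. Let $\Gamma=\bigsqcup_t t\Gamma'$ be a finite coset decomposition. A pseudo-orbit of $\Gamma$ restricts to an $O(\delta)$-pseudo-orbit of $\Gamma'$, and $y_{t\gamma'}=ty_{\gamma'}+O(\delta)$. Conversely, the formula $y_{t\gamma'}=ty_{\gamma'}$ extends pseudo-orbits from $\Gamma'$ to $\Gamma$. Similarly, a pseudo-orbit is constant up to $O(\delta)$ on the cosets of a finite normal subgroup that acts trivially.

For the twist, use a $\kappa$-invariant norm and the substitution $y_\gamma\mapsto\kappa(\gamma)y_\gamma$. The remaining assertions are immediate. ∎

Put $|g|=d(o,go)$, where $o$ is a point of the symmetric space of $G$. This function is symmetric and subadditive. In any fixed representation $\|g\|\le Ce^{C|g|}$. A lattice has at most $Ce^{CR}$ elements with $|\gamma|\le R$.

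**Lemma 2.** Let $\Gamma$ be a lattice in $G$ and $V$ a representation of $G$. There is $C$ such that every 1-pseudo-orbit satisfies
$$|y_{\gamma\eta}-\gamma y_\eta|\le Ce^{C|\gamma|}\qquad(\gamma,\eta\in\Gamma).$$

*Proof.* We claim that there is a path $1=\gamma_0,\dots,\gamma_m=\gamma$ with $s_i:=\gamma_i\gamma_{i-1}^{-1}\in S$ and $|\gamma_i|\le C(1+|\gamma|)$ for all $i$.

The claim does not depend on $S$. It passes to finite-index overgroups, to extensions with finite kernel, and to direct products. So we may assume that $G$ is adjoint without compact factors and that $\Gamma$ is irreducible.

If the rank is at least 2, the Lubotzky–Mozes–Raghunathan theorem [LMR] gives $|\gamma|_S\le C(1+|\gamma|)$, and a shortest word works.

In rank one, $\Gamma$ acts cocompactly on the complement $X_0$ of an invariant, possibly empty, family of open horoballs with disjoint closures. We may take $o\in X_0$. Consider the geodesic from $o$ to $\gamma^{-1}o$, and project each piece inside a horoball radially to its boundary. Each point moves at most $|\gamma|$, so we obtain a path in $X_0$ within $2|\gamma|$ of $o$. Choose orbit points $\gamma_i^{-1}o$ at bounded distance from this path, with consecutive ones at bounded distance from each other. This proves the claim.

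Erasing loops gives $m\le Ce^{C|\gamma|}$. The lemma now follows from
$$y_{\gamma\eta}-\gamma y_\eta=\sum_{i=1}^m\gamma\gamma_i^{-1}\bigl(y_{\gamma_i\eta}-s_iy_{\gamma_{i-1}\eta}\bigr).\qquad∎$$

**Lemma 3.** Let $\mathcal F$ be a finite-dimensional normed space of vector-valued real-analytic functions on a connected Lie group. Let $\mu$ be an absolutely continuous probability measure on the group. There is $c>0$ such that $\mu\{|f|\ge c\|f\|\}\ge 2/3$ for every $f\in\mathcal F$.

*Proof.* Otherwise there are unit vectors $f_j\to f$ with $\mu\{|f_j|<1/j\}>1/3$. Then $f$ vanishes on the limit superior of these sets, which has positive measure. By analyticity $f=0$, a contradiction. ∎

## 3. Proof of Theorem A

Let $\Gamma$ be a lattice in $G$ and $V$ an irreducible representation of $G$. Fix a maximal split abelian subalgebra $\mathfrak a$ and a system of positive restricted roots. Write $\mathfrak g=\mathfrak n^-\oplus\mathfrak g_0\oplus\mathfrak n^+$, $N^\pm=\exp\mathfrak n^\pm$ and $P=Z_G(\mathfrak a)N^-$.

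Let $\lambda$ be the highest restricted weight of $V$, and let $W$ be its weight space. Choose an inner product making the weight spaces orthogonal, and let $\pi:V\to W$ be the orthogonal projection. Since $P$ preserves $\ker\pi$, we have $\pi p=\pi p\pi$ for $p\in P$.

A *section* is a measurable function $\Phi:G\to W$ with
$$\Phi(pg)=\pi p\,\Phi(g)\qquad(p\in P,\ g\in G).$$
A section is *linear* if, for some $v\in V$, it equals $g\mapsto\pi gv$ almost everywhere.

Fix a 1-pseudo-orbit $(y_\gamma)$. The constants in Steps 1, 2 and 6 do not depend on it.

### Step 1. Extending the pseudo-orbit to $G$

Let $D(g)=\min_{\gamma\in\Gamma}|g\gamma^{-1}|$. This is a function on $G/\Gamma$, and $|D(hg)-D(g)|\le|h|$. Choose a minimizer $\gamma(g)$ measurably, with $\gamma(g)=g$ for $g\in\Gamma$. Put
$$Y(g)=g\gamma(g)^{-1}y_{\gamma(g)}.$$
With $\gamma=\gamma(g)$ and $\gamma'=\gamma(hg)$, we have $|\gamma'\gamma^{-1}|\le2|h|+2D(g)$ and
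$$Y(hg)-hY(g)=hg\gamma'^{-1}\bigl(y_{\gamma'}-\gamma'\gamma^{-1}y_\gamma\bigr).$$
Lemma 2 therefore gives
$$|Y(hg)-hY(g)|\le Ce^{C(|h|+D(g))}.\tag{1}$$

For $a\in G$, the set $G_a=\{g: D(a^ng)=o(n)\text{ as }n\to+\infty\}$ is conull. Indeed, Birkhoff's theorem applied to the bounded function $D(ag)-D(g)$ shows that $D(a^ng)/n$ converges almost everywhere. It tends to 0 in measure, because $a$ preserves the finite measure on $G/\Gamma$.

### Step 2. The boundary section

Call $a\in\exp\mathfrak a$ *admissible* if $\log a$ lies in the closed positive chamber and $\lambda(\log a)>0$. Let $\pi_a$ be the spectral projection of $a$ for the eigenvalues greater than 1. Then $\pi\pi_a=\pi$.

The group $P_a=\{p:\sup_{n\ge0}|a^npa^{-n}|<\infty\}$ contains $P$ and the centralizer of $a$. It preserves $G_a$ under left multiplication. It also preserves $\ker\pi_a$, which is the set of vectors with bounded forward $a$-orbit.

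For $g\in G_a$ define
$$F_a(g)=\lim_{n\to\infty}a^{-n}\pi_aY(a^ng),$$
and put $F_a=0$ elsewhere. We have $\|a^{-n}\pi_a\|\le e^{-cn}$ for some $c>0$. So (1) shows that the limit exists and that, on $G_a$,
$$|F_a(g)-\pi_aY(g)|\le B_a(g):=C\sum_{n\ge0}e^{-cn+CD(a^ng)}<\infty.\tag{2}$$
The function $B_a$ is right $\Gamma$-invariant and independent of the pseudo-orbit.

For $p\in P_a$ and $g\in G_a$, (1) gives $Y(a^npg)=a^npa^{-n}Y(a^ng)+O(e^{CD(a^ng)})$. Apply $a^{-n}\pi_a$ and use $\pi_ap=\pi_ap\pi_a$. This yields $F_a(pg)=\pi_apF_a(g)$. Thus $\Phi_a:=\pi F_a$ satisfies
$$\Phi_a(pg)=\pi pF_a(g)\qquad(p\in P_a).\tag{3}$$
In particular $\Phi_a$ is a section.

If $a$ and $b$ are both admissible, then $\Phi_a=\Phi_b$ almost everywhere. Indeed, for almost every $g$ and all $n\geq0$,
$$e^{n\lambda(\log b)}|(\Phi_a-\Phi_b)(g)|=|(\Phi_a-\Phi_b)(b^ng)|\le(B_a+B_b)(b^ng).$$
By Poincaré recurrence on $G/\Gamma$, the right side has finite lower limit for almost every $g$.

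Fix one admissible $b$, and write $\Phi=\Phi_b$ and $B=B_b$.

### Step 3. Using the rank assumption

Assume now that the image of $G$ has real rank at least 2. Write $\lambda$ as a nonnegative combination of simple roots. A nonzero dominant weight of an irreducible root system has all its coefficients positive. Hence every simple root of a noncompact factor that acts nontrivially has a positive coefficient. There are at least two such roots.

For a simple root $\alpha$, define $a_\alpha$ by $\alpha(\log a_\alpha)=0$ and $\beta(\log a_\alpha)=1$ for the other simple roots $\beta$. By the previous paragraph, $a_\alpha$ is admissible. Let $L_\alpha$ be the identity component of its centralizer. By (3), for each $l\in L_\alpha$,
$$\Phi(lg)=\pi lF_{a_\alpha}(g)\quad\text{for almost every }g.\tag{4}$$
The Lie algebra of $L_\alpha$ contains $\mathfrak g_0$ and $\mathfrak g_{\pm\alpha}$. So these Lie algebras together generate $\mathfrak g$.

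### Step 4. The section is essentially bounded on compact sets

Choose a compactly supported, absolutely continuous probability measure $\mu_\alpha$ on each $L_\alpha$. Apply Lemma 3 to the functions $l\mapsto\pi lv$ on $L_\alpha$, with a norm satisfying $\|f\|\ge|f(1)|$. By (4) and Fubini's theorem, there is $c>0$ such that, for almost every $g$,
$$\mu_\alpha\{l:|\Phi(lg)|\ge c|\Phi(g)|\}\ge2/3.$$
With $E_t=\{|\Phi|>t\}$, this gives
$$\mathbf 1_{E_t}(g)\le2\int\mathbf 1_{E_{ct}}(lg)\,d\mu_\alpha(l)\quad\text{for almost every }g.\tag{5}$$

Since the Lie algebras of the $L_\alpha$ generate $\mathfrak g$, some product map $L_{\alpha_m}\times\dots\times L_{\alpha_1}\to G$ is a submersion at some point. By analyticity it is a submersion almost everywhere. So $\nu=\mu_{\alpha_m}*\dots*\mu_{\alpha_1}$ is absolutely continuous on $G$, with compact support. Iterating (5) gives
$$\mathbf 1_{E_t}(g)\le2^m\nu(E_{c^mt}\,g^{-1})\quad\text{for almost every }g.$$

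Let $Q$ be compact. As $t\to\infty$, the Haar measure of $E_{c^mt}\cap(\operatorname{supp}\nu)Q$ tends to 0. By absolute continuity, the right side above tends to 0 uniformly for $g\in Q$. Once it is less than 1, the set $E_t\cap Q$ is null.

### Step 5. The section is linear

Let $G$ act on distributions by $(h\cdot f)(g)=f(h^{-1}g)$, and let $\mathfrak g$ act by the derivative of this action. Write $\mathcal U$ for enveloping algebras.

Identify $W^*$ with the functionals on $V$ that vanish on $\ker\pi$. This is the weight space of $V^*$ of lowest weight $-\lambda$. For a locally integrable section $\Phi$, the map $j:\xi\mapsto\xi\circ\Phi$ from $W^*$ to distributions is $P$-equivariant. By the Poincaré–Birkhoff–Witt theorem,
$$Z:=\mathcal U(\mathfrak g)\,jW^*=\mathcal U(\mathfrak n^+)\,jW^*.$$

**Lemma 4.** If $Z$ is finite-dimensional, then $\Phi$ is linear.

*Proof.* Let $Z'\subset V^*\oplus Z$ be the $\mathfrak g$-module generated by the graph of $j$. It is already generated by this graph under $\mathfrak n^+$, so its $(-\lambda)$-weight space is exactly the graph. Hence the kernel of the projection $Z'\to V^*$ does not have the weight $-\lambda$.

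By complete reducibility this kernel has a complementary submodule. The complement contains the graph, so it is all of $Z'$. Thus the projection is injective. It is surjective because $V^*$ is irreducible. Therefore $j$ extends to a $\mathfrak g$-homomorphism $J:V^*\to Z$.

Define a $V$-valued distribution $F$ by $\xi\circ F=J\xi$. Then $\pi F=\Phi$. Equivariance of $J$ says that every right-invariant vector field annihilates $g^{-1}F(g)$. So $g^{-1}F(g)$ is a constant $v$, and $\Phi(g)=\pi gv$. ∎

We now check the hypothesis of Lemma 4. Let $\alpha$ be simple, $X\in\mathfrak g_\alpha$, and $d=\dim V$. Each function $t\mapsto\pi\exp(tX)v$ is a polynomial of degree less than $d$. So (4) gives
$$(\exp(tX)-1)^d\,j\xi=0\qquad(t\in\mathbb R,\ \xi\in W^*).$$
Dividing by $t^d$ and letting $t\to0$ gives $X^dj\xi=0$. Since $\operatorname{ad}X$ is nilpotent, $X$ is locally nilpotent on all of $Z$.

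The module $Z$ is a sum of finite-dimensional $\mathfrak a$-weight spaces. Its weights lie in $-\lambda+Q_+$, where $Q_+$ is the set of nonnegative integer combinations of simple roots. In particular, elements of $\mathfrak g_{-\alpha}$ are also locally nilpotent.

Choose $X\in\mathfrak g_\alpha$ and $X^-\in\mathfrak g_{-\alpha}$ forming an $\mathfrak{sl}_2$-triple with the coroot of $\alpha$. The operator $e^Xe^{-X^-}e^X$ is defined on $Z$ and permutes the weight spaces by the reflection in $\alpha$. So the set of weights is invariant under the Weyl group. If $w_0$ is the longest element, all weights therefore lie in the finite set
$$(-\lambda+Q_+)\cap(-w_0\lambda-Q_+).$$
Hence $Z$ is finite-dimensional, and $\Phi(g)=\pi gv$ almost everywhere for some $v\in V$.

### Step 6. The orbit of $v$ shadows

Let $\gamma\in\Gamma$. By (1), (2) and the right $\Gamma$-invariance of $B$, for almost every $h\in G$,
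$$|\pi h(\gamma v-y_\gamma)|\le|\Phi(h\gamma)-\pi Y(h\gamma)|+|Y(h\gamma)-hY(\gamma)|\le B(h)+Ce^{C|h|}.$$
Fix an absolutely continuous probability measure on $G$. Choose $R$ so that the right side is at most $R$ on a set of measure at least $2/3$. This $R$ depends on neither $\gamma$ nor the pseudo-orbit.

By irreducibility, the map sending $w\in V$ to the function $h\mapsto\pi hw$ is injective. Lemma 3, with $|w|$ as the norm, gives $c|\gamma v-y_\gamma|\le R$. This proves Theorem A(1).

### Proof of Theorem A(2)

Shadowing implies expansivity by Lemma 1(a). Conversely, let $\rho$ be an expansive representation of a higher-rank lattice $\Gamma$.

By Selberg's lemma and Lemma 1(b), we may assume that $\rho(\Gamma)$ is torsion-free. Then $\rho$ factors through the image of $\Gamma$ in the adjoint group modulo its compact factors, since this projection has finite kernel on $\Gamma$. Using Lemma 1(b) again, we may assume that $G$ is the group of real points of an algebraically simply connected group and has no compact factors.

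Margulis superrigidity ([Mar], in the form given in [FM]) now says that $\rho(\gamma)=\rho_0(\gamma)\kappa(\gamma)$. Here $\rho_0$ is a representation of $G$, and $\kappa$ is a representation of $\Gamma$ with bounded image that commutes with $\rho_0(G)$.

A $\rho_0(G)$-fixed vector has a bounded $\Gamma$-orbit, so it is zero. Every irreducible summand of $\rho_0$ is therefore nontrivial, and its image has rank at least 2. Part 1 and Lemma 1(b) finish the proof. ∎

## 4. Actions on nilmanifolds

**Lemma 5.** Let $V$ be a topologically Anosov representation of $\Gamma$, and let $\Gamma$ act by homeomorphisms on a compact space $X$. Let $w_\gamma:X\to V$ be continuous maps satisfying
$$w_{\gamma\eta}(x)=w_\gamma(\eta x)+\gamma w_\eta(x).$$
Then there is a continuous $\varphi:X\to V$ with $w_\gamma(x)=\varphi(\gamma x)-\gamma\varphi(x)$.

*Proof.* For each $x$, the family $(w_\gamma(x))_\gamma$ is a $\delta$-pseudo-orbit, where $\delta=\max_{s\in S}\|w_s\|_\infty$. So there is a vector $\varphi(x)$ with
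$$|w_\gamma(x)+\gamma\varphi(x)|\le L\delta\qquad(\gamma\in\Gamma).$$
By expansivity, $\varphi(x)$ is the only vector for which the left side is bounded. Thus $\varphi$ is bounded and has closed graph, so it is continuous. Finally,
$$w_\gamma(\eta x)+\gamma\bigl(w_\eta(x)+\eta\varphi(x)\bigr)=w_{\gamma\eta}(x)+\gamma\eta\varphi(x)$$
is bounded in $\gamma$. Uniqueness gives $\varphi(\eta x)=w_\eta(x)+\eta\varphi(x)$. ∎

### Proof of Theorem B(1)

Let $\widetilde\Gamma$ be the group of pairs consisting of an element $\gamma\in\Gamma$ and a lift of $f_\gamma$ to $N$. It acts on $N$ and fits into an exact sequence
$$1\to\Lambda\to\widetilde\Gamma\to\Gamma\to1,$$
which we do not assume to split. By Mal'cev's theorem, conjugation by $\tau\in\widetilde\Gamma$ on $\Lambda$ extends uniquely to an automorphism $\theta_\tau$ of $N$. These automorphisms induce the linear data.

For a continuous $\Lambda$-equivariant map $\tilde h:N\to N$, put
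$$u_\tau(x)=\theta_\tau(\tilde h(x))^{-1}\,\tilde h(\tau x).$$
Each $u_\tau$ is $\Lambda$-invariant, so it is a continuous function on $M$. Moreover,
$$u_{\tau\tau'}(x)=\theta_\tau(u_{\tau'}(x))\,u_\tau(\tau'x),\qquad u_\ell\equiv\ell\quad(\ell\in\Lambda).\tag{6}$$

We show by induction on $i$ that $\tilde h$ can be chosen so that every $u_\tau$ is constant modulo $N_i$. For $i=1$, take the identity map. Given $\tilde h$ for $i$, define
$$w_\tau(x,x')=u_\tau(x)u_\tau(x')^{-1}N_{i+1}\in V_i\qquad(x,x'\in M).$$
Since $V_i$ is central in $N/N_{i+1}$, (6) gives
$$w_{\tau\tau'}(x,x')=w_\tau(\tau'x,\tau'x')+\tau w_{\tau'}(x,x'),\qquad w_\ell=0\quad(\ell\in\Lambda).$$
So $w$ descends to a cocycle of $\Gamma$ itself, over the diagonal action on $M\times M$. This is why no lift of the action is needed.

Lemma 5 gives a continuous $\varphi:M\times M\to V_i$ with
$$w_\gamma(x,x')=\varphi(f_\gamma x,f_\gamma x')-\gamma\varphi(x,x').$$
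The function $\varphi(x,x')+\varphi(x',x'')-\varphi(x,x'')$ on $M^3$ is bounded and $\Gamma$-equivariant. By expansivity it vanishes. Hence $\varphi(x,x')=\psi(x)-\psi(x')$, where $\psi=\varphi(\cdot,x_0)$ for any fixed $x_0$.

Lift $\psi$ to a continuous map $\hat\psi:M\to N_i$, and replace $\tilde h$ by the pointwise product $\tilde h\hat\psi^{-1}$. This replaces $u_\tau(x)$ by $\theta_\tau(\hat\psi(x))u_\tau(x)\hat\psi(\tau x)^{-1}$, and hence replaces $w$ by 0. The induction is complete.

In the end each $u_\tau$ is a constant $c_\tau$, and
$$\tilde h(\tau x)=\theta_\tau(\tilde h(x))\,c_\tau.\tag{7}$$
By (6), the maps $n\mapsto\theta_\tau(n)c_\tau$ form an action of $\widetilde\Gamma$ in which $\Lambda$ acts by left translation. This action descends to an affine action $(A_\gamma)$ on $M$, and $\tilde h$ descends to a semiconjugacy $h$. The function $x^{-1}\tilde h(x)$ is a map from $M$ to the contractible group $N$, so $h$ is homotopic to the identity. In particular $h$ is surjective.

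For uniqueness, any other such semiconjugacy has a $\Lambda$-equivariant lift $\tilde hb$, with $b:M\to N$ continuous, that satisfies (7) with other constants $c'_\tau$. Then $b(\tau x)=c_\tau^{-1}\theta_\tau(b(x))c'_\tau$, and so
$$b(\tau x)b(\tau x')^{-1}=c_\tau^{-1}\,\theta_\tau\bigl(b(x)b(x')^{-1}\bigr)\,c_\tau.$$
If $b(x)b(x')^{-1}$ always lies in $N_i$, its image in $V_i$ is bounded and equivariant, hence zero. By induction, $b$ is constant. ∎

### Proof of Theorem B(2)

First let a finite-index subgroup $\Gamma'$ act affinely, by $x\mapsto\gamma x+c(\gamma)$, on a torus $T$ with linear data $V_i$. We show that it has a finite orbit.

By Lemma 1(b) and Lemma 5 with $X$ a point, $H^1(\Gamma',V_i)=0$. The cocycle group $Z^1(\Gamma',T)$ is a closed subgroup of a finite power of $T$. Its identity component is the image of $Z^1(\Gamma',V_i)$, so it consists of coboundaries. Hence $qc$ is a coboundary for some integer $q\geq1$. Since $T$ is divisible, there is $t\in T$ with $q(\gamma t+c(\gamma)-t)=0$ for all $\gamma\in\Gamma'$. The orbit of $t$ is finite.

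The action $(A_\gamma)$ descends to each $M_i=\Lambda N_i\backslash N$. If it has a finite orbit in $M_i$, then a finite-index subgroup acts affinely on a fibre of $M_{i+1}\to M_i$. This fibre is a torus as above, so there is a finite orbit in $M_{i+1}$. By induction, some point $\Lambda n_0\in M$ has a stabilizer $\Gamma'$ of finite index.

The stabilizer of $n_0$ for the affine action of $\widetilde\Gamma$ projects isomorphically onto $\Gamma'$. The original action of this subgroup of $\widetilde\Gamma$ on $N$ is the required lift. ∎

### Proof of Theorem B(3)

Give $N$ a left-invariant Riemannian metric, and write $|n|=d(1,n)$. An affine action satisfies $A_\gamma(xn)=A_\gamma(x)\sigma_\gamma(n)$, where $\sigma:\Gamma\to\operatorname{Aut}N$ is a homomorphism inducing the linear data. By compactness, there is $r>0$ such that $xn=x$ and $|n|<r$ imply $n=1$.

Suppose two orbits stay sufficiently close, say $A_\gamma(xn)=A_\gamma(x)n_\gamma$ with $n_1=n$ and all $n_\gamma$ small. Then $n_{s\gamma}=\sigma_s(n_\gamma)$, so the $\sigma$-orbit of $n$ is bounded. Projecting successively to the $V_i$ gives $n=1$. So the action is expansive.

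Now let $(x_\gamma)$ be a $\delta$-pseudo-orbit. Write $x_{s\gamma}=A_s(x_\gamma)\epsilon_{s,\gamma}$ with $|\epsilon_{s,\gamma}|\le\delta$. To the edge from $\gamma$ to $s\gamma$ attach the map $z\mapsto\sigma_s(z)\epsilon_{s,\gamma}$ of $N$.

The composition of these maps around a loop based at $\gamma$ has the form $z\mapsto zn$, where $x_\gamma n=x_\gamma$. For the finitely many defining relators, including the words $ss^{-1}$, we have $|n|=O(\delta)$. So $n=1$ if $\delta$ is small, and then the composition around every loop is trivial. We obtain $y_\gamma\in N$ with
$$y_1=1,\qquad \sigma_s(y_\gamma)^{-1}y_{s\gamma}=\epsilon_{s,\gamma},\qquad x_\gamma=A_\gamma(x_1)y_\gamma.$$

We claim that any family $y_\gamma\in N_i$ with errors $\epsilon_{s,\gamma}=\sigma_s(y_\gamma)^{-1}y_{s\gamma}$ of size $O(\delta)$ can be written as $y_\gamma=\sigma_\gamma(n)b_\gamma$ with $|b_\gamma|=O(\delta)$. We use downward induction on $i$. Shadowing in $V_i$ gives
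$$y_\gamma=\sigma_\gamma(n)\,y'_\gamma\, b_\gamma,\qquad n,b_\gamma\in N_i,\quad |b_\gamma|=O(\delta),\quad y'_\gamma\in N_{i+1}.$$
The errors of $y'$ are $\sigma_s(b_\gamma)\epsilon_{s,\gamma}b_{s\gamma}^{-1}$, of size $O(\delta)$. The induction hypothesis applies to $y'$ and proves the claim.

For $i=1$ we get $x_\gamma=A_\gamma(x_1n)b_\gamma$, which is Lipschitz shadowing. ∎

### Proof of Theorem C

(1) Lattices in $G$ are finitely presented. Apply Theorem A(2), Theorem B and [CL].

(2) The given element $f_{\gamma_0}$ is conjugate to a hyperbolic affine map by a homeomorphism $h_0$ homotopic to the identity. For Anosov diffeomorphisms this is the Franks–Manning theorem [F, Man]. For topologically Anosov homeomorphisms of tori it is Hiraide's theorem [Hi].

So $\gamma_0$ is hyperbolic on every $V_i$, and the linear data are expansive. Let $h$ be given by part 1. By uniqueness in Theorem B(1), applied to $\langle\gamma_0\rangle$, the maps $h$ and $h_0$ differ by a translation. Thus $h$ is a homeomorphism. By Theorem B(3), the action is topologically Anosov.

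(3) First let $M$ be a nilmanifold. By Theorem B(2), the action of a finite-index subgroup lifts. This subgroup contains a power of the Anosov element. By [BRW, Theorem 1.7], a further finite-index subgroup is conjugated to an action by automorphisms by a $C^\infty$ diffeomorphism homotopic to the identity. By uniqueness, $h$ differs from this diffeomorphism by a translation. So $h$ is a $C^\infty$ conjugacy for all of $\Gamma$.

An infranilmanifold has a characteristic nilmanifold cover, whose finite deck group $F$ acts faithfully on $V_1$. The lifts to this cover form an extension $1\to F\to\widehat\Gamma\to\Gamma\to1$. Take a finite-index subgroup of $\widehat\Gamma$ with torsion-free image in $\mathrm{GL}(V_1)$. It meets $F$ trivially, so it is isomorphic to a higher-rank lattice.

By Lemma 1(b), Theorem B applies to $\widehat\Gamma$. The previous argument shows that the resulting $h$ is a $C^\infty$ diffeomorphism. It conjugates $F$ to a free affine action, and so it descends to the required conjugacy of the quotients. ∎

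## 5. Rank one: proof of Theorem D

We use the notation of §3, with complex duals and complex-valued distributions. Steps 1, 2 and 6 and Lemma 4 did not use the rank assumption.

Put $a_t=\exp(tH)$. Let $X_\beta$ be root vectors for the simple roots of $\mathfrak g_{\mathbb C}$, and let $\mathfrak u$ be the sum of the positive root spaces. Let $\xi_0\in W^*$ be a lowest weight vector of $V^*$. It generates $W^*$ under $\mathfrak u\cap(\mathfrak g_0)_{\mathbb C}$. We use the standard presentation of $V^*$ [Hu, §21.4]:

> The annihilator of $\xi_0$ in $\mathcal U(\mathfrak u)$ is the left ideal generated by the elements $X_\beta^{m_\beta}$, for all simple roots $\beta$.

For a locally integrable section $\Phi$, put $f=\xi_0\circ\Phi$. Consider the equations
$$X_\beta^{m_\beta}f=0.\tag{$E_\beta$}$$
For $\beta\notin\mathcal B$ the equation is automatic, because $j$ is $P$-equivariant.

### 5.1. Sufficiency

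Let $\Phi$ be the section attached to a 1-pseudo-orbit. Since $\Gamma$ is cocompact, $D$ is bounded. By (1) and (2), $\Phi$ is locally bounded, and
$$\sup_{g\in G,\ h\in Q}|\Phi(hg)-\pi hY(g)|<\infty\quad\text{for every compact }Q.\tag{8}$$

We claim that $(E_\beta)$ holds whenever $\beta\in\mathcal B$ and $m:=m_\beta<\lambda$. Put $u=X_\beta^mf$, so that $a_t\cdot u=e^{(m-\lambda)t}u$. Choose $\psi\in C_c^\infty(N^+)$ with integral 1, and write $\psi*u=\int\psi(n)\,n\cdot u\,dn$.

Integration by parts gives $\psi*u=\psi'*f$ for some $\psi'\in C_c^\infty(N^+)$. Since $X_\beta^m\xi_0=0$, convolution with $\psi'$ annihilates every function $g\mapsto\xi_0(gv)$. Hence
$$(\psi*u)(g)=\int\psi'(n)\,\xi_0\bigl(\Phi(n^{-1}g)-\pi n^{-1}Y(g)\bigr)\,dn,$$
which is bounded on $G$ by (8).

Let $\psi_t$ be the image of the measure $\psi\,dn$ under $n\mapsto a_{-t}na_t$. As $t\to+\infty$, we have $\psi_t*u\to u$ as distributions. On the other hand,
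$$\psi_t*u=e^{(m-\lambda)t}\,a_{-t}\cdot(\psi*u)\longrightarrow0$$
uniformly. So $u=0$, which proves the claim.

If $m_\beta<\lambda$ for every $\beta\in\mathcal B$, then all the equations $(E_\beta)$ hold. By the presentation above, $Z=\mathcal U(\mathfrak u)f$ is finite-dimensional.

For $\mathfrak{sl}_2(\mathbb C)$, one equation suffices. Here $W$ is a line, $N^+\cong\mathbb C$, and $X_\beta$ is a multiple of $\partial_z$ or $\partial_{\bar z}$. So $(E_\beta)$ is an elliptic equation in the charts $n\mapsto Png$ of the compact surface $P\backslash G$. Its locally bounded solutions are smooth, and they form a finite-dimensional space by interior estimates and the Arzelà–Ascoli theorem. This space is invariant under right translation. Thus $f$ is a matrix coefficient of a finite-dimensional representation, and again $Z$ is finite-dimensional.

In both cases, Lemma 4 and Step 6 give shadowing.

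### 5.2. Necessity

Suppose the condition of Theorem D fails.

**A nonlinear section.** There is a smooth section $\Phi$ that is not linear and satisfies $(E_\beta)$ for every $\beta\in\mathcal B$ with $m_\beta<\lambda$.

If there is no such $\beta$, this is clear, because the smooth sections form an infinite-dimensional space. The remaining case is $\mathfrak g=\mathfrak{su}(n,1)$, with $\mathcal B=\{\beta,\beta'\}$ and $m_\beta<\lambda\le m_{\beta'}$.

The fundamental representation attached to $\beta'$ is $\mathbb C^{n,1}$ or its dual. Let $\xi'$ be a lowest weight functional on it. Then $X_\beta\xi'=0$, and the line $\mathbb C\xi'$ is $P$-invariant. Also $\xi'$ is the Hermitian product with an isotropic vector, so it does not vanish on negative vectors. For $v_2$ negative and $v_1$ independent of $v_2$, the function
$$q(g)=\xi'(gv_1)/\xi'(gv_2)$$
is well defined on the adjoint group, hence on $G$. It is analytic, nonconstant, left $P$-invariant, and annihilated by $X_\beta$.

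For $v\ne0$, the sections $q(g)^k\pi gv$ with $k\ge0$ are linearly independent and satisfy $(E_\beta)$. Linear sections form a finite-dimensional space, so one of these is not linear.

**Approximation by linear sections.** Grade $\mathcal U(\mathfrak u)$ by the eigenvalues of $\operatorname{ad}H$, which are nonnegative. By the presentation of $V^*$, a homogeneous element of degree less than $\lambda$ that annihilates $\xi_0$ also annihilates $f$. So $u\xi_0\mapsto uf$ is a well-defined linear map on the span of the vectors $u\xi_0$ with $\deg u<\lambda$. Extend it linearly to $V^*$ and dualize. We get a smooth map $v:G\to V$ with
$$(u\cdot j\xi)(g)=(u\xi)(v(g))\qquad(\xi\in W^*,\ \deg u<\lambda).$$

Thus all derivatives of weighted degree less than $\lambda$ of the function $n\mapsto\Phi(ng)-\pi nv(g)$ on $N^+$ vanish at $n=1$. Let $K$ be a maximal compact subgroup with $G=K\{a_t:t\geq0\}K$. For $k\in K$, $t\ge0$, and $n$ in a fixed compact subset of $N^+$, put $n_t=a_{-t}na_t$. Taylor's formula in exponential coordinates gives
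$$\Phi(na_tk)-\pi na_tv(k)=e^{\lambda t}\bigl(\Phi(n_tk)-\pi n_tv(k)\bigr)=O(1).\tag{9}$$
By $P$-equivariance, the left side remains bounded when $n$ ranges over any compact subset of the open conull set $PN^+$.

**The pseudo-orbit.** For each $g\in G$, choose a decomposition $g=k'a_tk$ with $t\ge0$, and put
$$Y(g)=k'a_tv(k),\qquad R_g(h)=\Phi(hg)-\pi hY(g).$$
Call a family of functions on $G$ *bounded in measure* if, on each compact set, the Haar measure of the set where the norm exceeds $T$ tends to 0 as $T\to\infty$, uniformly over the family. This property is preserved under right translation by the elements of a compact set. So by (9), the family $(R_g)_{g\in G}$ is bounded in measure.

For $s\in S$ we have
$$\pi h\bigl(Y(sg)-sY(g)\bigr)=R_g(hs)-R_{sg}(h).$$
By Lemma 3, $Y(sg)-sY(g)$ is bounded. Thus $Y|_\Gamma$ is a $\delta$-pseudo-orbit for some $\delta$.

Suppose it stays at bounded distance from the orbit of a vector $v_0$. Put $\Psi(g)=\Phi(g)-\pi gv_0$. Then the functions $h\mapsto\Psi(h\gamma)$, for $\gamma\in\Gamma$, are bounded in measure. Since $G=Q\Gamma$ for a compact set $Q$, so are the functions $h\mapsto\Psi(hg)$, for $g\in G$.

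But $\Psi$ is a smooth section with $\Psi(g_0)\ne0$ for some $g_0$. Since $\pi p$ is invertible on $W$, for every $pn\in PN^+$,
$$|\Psi(pna_tg_0)|=e^{\lambda t}\,|\pi p\,\Psi(n_tg_0)|\longrightarrow\infty.$$
This contradiction shows that shadowing fails. ∎

The necessity proof used only that $\Gamma$ is finitely generated and that $G=Q\Gamma$ with $Q$ compact. It therefore applies to dense subgroups too. For example, $\mathrm{SL}_2(\mathbb Z[\sqrt2])$ does not have shadowing on $\mathbb R^2$. So in Theorem A(1), the rank of the image cannot be replaced by the rank of $G$, even for irreducible lattices.

### 5.3. A rigid action of a 3-manifold group

Let $\Gamma$ be a torsion-free finite-index subgroup of the norm-one units of an order in a quaternion division algebra over $\mathbb Q(i)$. It is a cocompact lattice in $\mathrm{SL}_2(\mathbb C)$ and the fundamental group of a closed hyperbolic 3-manifold.

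Let $F$ be a quadratic extension of $\mathbb Q(i)$ that splits the algebra. Then $\Gamma$ preserves a lattice in $\mathrm{Sym}^3(F^2)\cong\mathbb Q^{16}$. The corresponding real representation is the sum of two copies of $\mathrm{Sym}^3\mathbb C^2$, which has shadowing by Theorem D.

We obtain an action on $\mathbb T^{16}$ in which every nontrivial element is Anosov. By Theorem B, this action has shadowing, and every action of $\Gamma$ by homeomorphisms of $\mathbb T^{16}$ with the same linear data is semiconjugate to an affine action.
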